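\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\AAA}{\mathbb A}
\newcommand{\TT}{\mathbb T}\newcommand{\GG}{\mathbb G}
\newcommand{\calx}{\mathcal X}\newcommand{\calg}{\mathcal G}\newcommand{\calk}{\mathcal K}
\newcommand{\Ql}{\overline{\QQ}_\ell}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\spe}{\operatorname{sp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Functional equation of the standard $L$-function for $E_{7,3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of the adjoint group of type $E_{7,3}$ which is a discrete series of sufficiently regular weight at infinity and is Steinberg at one prime. We prove that its completed standard $L$-function, of degree $56$, is entire and satisfies a functional equation. We also prove that $\pi$ is tempered at almost all primes and transfers to $GL_{56}$ over a totally real field. No Whittaker model is assumed, so the results apply to vector valued holomorphic cusp forms on the exceptional domain. The geometric input is the Eichler--Shimura congruence relation for the exceptional modular variety, which we prove in every weight and level.
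\end{abstract}
\maketitle

\section{Introduction}

A basic problem about a Hecke eigenform is to continue its standard $L$-function and to prove its functional equation. For holomorphic cusp forms on the $27$-dimensional exceptional domain, the functional equation has been known, to our knowledge, only for lifts. Kim and Yamauchi \cite{KY} lifted a primitive form $f$ for $SL_2(\ZZ)$ to a cusp form $F_f$ for Baily's group \cite{Ba1}, with standard $L$-function
\[L(s,\mathrm{Sym}^3\pi_f)\prod_{i=-4}^4L(s+i,\pi_f)\prod_{i=-8}^8L(s+i,\pi_f).\]
Katsurada, Kim and Yamauchi \cite{KKY} expressed the period of $F_f$ by values of $L(s,\mathrm{Sym}^2\pi_f)$. In both results the arithmetic of $F_f$ is reduced to that of $f$.

For an eigenform which is not a lift, Langlands \cite{La} obtained meromorphic continuation from an Eisenstein series on $E_8$. The functional equation of Shahidi \cite{Sha} and the integral of Ginzburg \cite{Gi} require a Whittaker model, which a holomorphic form does not have. The analogous problem for the spin $L$-function was treated by Pollack \cite{Po} for $GSp_6$. Kret and Shin \cite{KrS} treated $GSp_{2n}$ through Galois representations, under hypotheses like ours. Their construction rests on moduli of abelian varieties, and the Shimura variety of type $E_7$ has no such description.

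Let $G$ be the adjoint group of Baily's group. It is split over every $\QQ_p$. Its dual group $\widehat G$ is simply connected of type $E_7$. We regard $\widehat G$ as a subgroup of $Sp_{56}$, and let $\Omega$ be the set of the $56$ weights. Let $V_\xi$ be the irreducible representation of $G$ with highest weight $\xi$, and let $\lambda$ be its infinitesimal character. We call $\xi$ \emph{$56$-regular} if $\xi$ is regular and the numbers $\langle\lambda,\beta\rangle$ $(\beta\in\Omega)$ are distinct. This excludes finitely many hyperplanes. For an automorphic representation $\pi$ with Satake parameters $c_p$ $(p\notin S)$, put $L^S(s,\pi)=\prod_{p\notin S}\det(1-c_pp^{-s})^{-1}$.

\begin{theorem}\label{main}
Let $\pi$ be a cuspidal representation of $G(\AAA)$. Suppose that $\pi_\infty$ is a discrete series with the infinitesimal character of $V_\xi$, where $\xi$ is $56$-regular, and that $\pi_v$ is the Steinberg representation for some prime $v$. Then there is a finite set $S$ of primes with the following properties.
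\begin{itemize}
\item[(1)] $\pi_p$ is tempered for every $p\notin S$.
\item[(2)] There are a totally real Galois extension $F/\QQ$ and an automorphic representation of $GL_{56}(\AAA_F)$ whose Satake parameter at almost every place $w\mid p$ is $c_p^{[F_w:\QQ_p]}$.
\item[(3)] There are Euler factors $L_p(s)$ $(p\in S)$ and a positive integer $N$ such that
\[\Lambda(s,\pi)=\prod_{\langle\lambda,\beta\rangle>0}\Gamma_\CC(s+\langle\lambda,\beta\rangle)\prod_{p\in S}L_p(s)\cdot L^S(s,\pi)\]
is entire and satisfies $\Lambda(s,\pi)=\pm N^{\frac12-s}\Lambda(1-s,\pi)$.
\end{itemize}
\end{theorem}

The factors $L_p(s)$ are those of a compatible system of Galois representations attached to $\pi$. At a fixed small level, the number of such $\pi$ grows like $\dim V_\xi$ \cite{Shi}. By Proposition \ref{steinberg}, each of them has the Hecke eigenvalues of a vector valued holomorphic cusp form. Theorem \ref{main} does not cover scalar weights, which are not $56$-regular, or forms of level one. The next theorem has no such restriction. Let $H_p(X)$ be the polynomial over the spherical Hecke algebra at $p$ whose Satake transform is $\det(X-p^{27/2}c)$, $c\in\widehat G$.

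\begin{theorem}\label{congruence}
Let $K=\prod K_p\subset G(\AAA_f)$ be neat, and let $X_K/\QQ$ be the Shimura variety of level $K$. There is a finite set $S$ of primes such that, for every prime $\ell$, every continuous representation $W$ of $K_\ell$ over $\Ql$, and every $p\notin S\cup\{\ell\}$, the interior cohomology $H^*_!(X_{K,\overline\QQ},W)$ is unramified at $p$ and is annihilated by $H_p(\Fr_p)$.
\end{theorem}

As in Wedhorn \cite{We} and B\"ultel \cite{Bu}, the main point is that Hecke correspondences acquire no extra components modulo $p$. They use abelian varieties for this. We use the Kodaira--Spencer map and a parallelogram law in the building, starting from the crystallinity theorem of \cite{PST}. Our use of the congruence relation to bound a monodromy group is modeled on Nekov\'a\v r \cite{Ne}. The congruences with supercuspidal forms in Section 5 follow Fintzen and Shin, and the appendix of Beuzart-Plessis, in \cite{FS}. The exclusion of poles by unitarity is the method of Kim and Shahidi \cite{KiS}.

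The sections are arranged as follows. Section 2 collects known results on $X_K$. In Section 3 we study Hecke correspondences modulo $p$. In Section 4 we prove Theorem \ref{congruence} by means of Fourier expansions. Section 5 compares $G$ with an inner form which is compact at infinity. The congruence relation says nothing about the multiplicities of the Frobenius eigenvalues, and in Section 6 we determine them by $\ell$-adic interpolation on that inner form. Theorem \ref{main} is proved in Section 7.

\smallskip
\noindent\textbf{Notation.} $\Fr_p$ is a geometric Frobenius element, $\chi$ is the cyclotomic character, and $\Gamma_\CC(s)=2(2\pi)^{-s}\Gamma(s)$. Interior cohomology is the image of $H_c^*$ in $H^*$. Given $\ell$, we fix an arbitrary isomorphism $\Ql\simeq\CC$. We put $\mathfrak g=\mathrm{Lie}\,G$, and $\mu$ denotes a minuscule cocharacter of $G$. It is conjugate to $-\mu$, and $\sum_{\alpha>0}|\alpha(\mu)|=27$.

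\section{The exceptional modular variety}

Fix a neat $K=\prod K_p$ and put $X=X_K$. It has dimension $27$ and reflex field $\QQ$. It carries a pro-\'etale $K_\ell$-torsor $\mathcal P_\ell$ for each $\ell$. The adjoint representation gives a bundle $\calg$ of Lie algebras with a connection $\nabla$ and a filtration $\calg=\Fil^{-1}\supset\Fil^0\supset\Fil^1$.

\begin{theorem}[\cite{PST}, \cite{DLLZ}, \cite{KP}, \cite{BST}]\label{model}
There are a finite set $S$ of primes and a smooth model $\calx$ of $X$ over $\ZZ[1/S]$ with the following properties.
\begin{itemize}
\item[(1)] $\calx$ is the complement of a relative normal crossing divisor in a smooth projective scheme. For every $\ell$, the torsor $\mathcal P_\ell$ extends to $\calx[1/\ell]$.
\item[(2)] $(\calg,\nabla,\Fil)$ extends to $\calx$. \'Etale locally, $\calg$ is the Chevalley Lie algebra filtered by $\mu$. The Kodaira--Spencer map $T_\calx\to\calg/\Fil^0$ is an isomorphism.
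\item[(3)] For $p\notin S$, the $p$-adic local system attached to $\mathfrak g$ is crystalline. It comes from a logarithmic Fontaine--Laffaille structure $\varphi$ on $\calg$ which respects the bracket. In particular $\varphi$ maps the Frobenius pull-back of $\sum_ip^{-i}\Fil^i$ onto $\calg$.
\end{itemize}
\end{theorem}

Here (2) and the first half of (1) follow by spreading out. The second half of (1) is in \cite{KP} and \cite{BST}. Assertion (3) is proved in \cite[Section 7 and Appendix]{PST}, using \cite{DLLZ}. We let $S$ contain $2$, $3$ and the primes at which $K_p$ is not hyperspecial.

Let $p\notin S\cup\{\ell\}$. By (1) and Abhyankar's lemma, $\mathcal P_\ell$ is tame along the boundary. So the geometric generic and special fibers have the same $H^*$ and $H^*_c$ with coefficients in any $W$, and these groups are unramified at $p$. For the same reason the monodromy of $\mathcal P_\ell$ on each component of $\calx_{\overline\FF_p}$ is open in $K_\ell$, as it is over $\CC$.

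Suppose that $\xi$ is regular. By \cite{Sa}, the irreducible unitary representations of $G(\RR)$ with infinitesimal character $\lambda$ are discrete series. There are $28$ of them, and they are indexed by the pairs $\pm\beta$ in $\Omega$. We denote them by $D_{\pm\beta}$. A discrete automorphic representation with such a component is cuspidal, by Wallach's theorem.

\begin{theorem}[{\cite[Section 4]{LLZ}}]\label{hodge}
Let $\xi$ be regular. Then $H^{27}_!(X_{\overline\QQ},V_\xi)$ is the cuspidal cohomology, and it is de Rham at $\ell$. Its Hodge--Tate weights are among the numbers $\frac{27}2+\langle\lambda,\beta\rangle$. The weights $\frac{27}2\pm\langle\lambda,\beta\rangle$ occur in the Hecke eigenspace of any cusp form of level $K$ with archimedean component $D_{\pm\beta}$.
\end{theorem}

For $\ell$ large, this cohomology is crystalline at $\ell$, by Theorem \ref{model} (3) and the comparison theorem of Faltings \cite{Fa}. It is pure of weight $27$ at $p\notin S\cup\{\ell\}$. Indeed the sheaf $V_\xi$ on $\calx_{\FF_p}$ is geometrically irreducible on each component and has trivial determinant. So it is pure of weight $0$ by \cite[Proposition VII.7]{Laf}, and Deligne's bounds on $H^{27}_c$ and $H^{27}$ apply.

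\section{Hecke correspondences modulo $p$}

Let $p\notin S$. Let $O$ be a complete discrete valuation ring with uniformizer $p$ and residue field $E$. Fix a split maximal torus of $G$ over $\ZZ_p$, with Lie algebra $\mathfrak t$. For a cocharacter $a$ of it, put
\[L_a=\mathfrak t_O\oplus\bigoplus_\alpha p^{\alpha(a)}\mathfrak g_{\alpha,O}.\]
The translates of $L_0$ under $G(O[1/p])$ are the hyperspecial vertices of the building. Any pair of them is a translate of some $(L_0,L_a)$, and the Weyl orbit of $a$ is its relative position.

\begin{lemma}\label{building}
Let $L,L',N,N'$ be such vertices. Suppose that $(L,N)$ and $(L',N')$ have relative position $\mu$, and that $(L,L')$ and $(N,N')$ have the same relative position. Then
\[\mathrm{length}\ \frac{L\cap L'}{L\cap L'\cap N\cap N'}\le27.\]
If equality holds, then $(L,L',N,N')$ is a translate of $(L_0,L_a,L_m,L_{a+m})$ for some $a$ and some Weyl conjugate $m$ of $\mu$.
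\end{lemma}

\begin{proof}
We may assume $(L,L')=(L_0,L_a)$. Then $N$ and $N'$ correspond to two $E$-points of the flag variety of type $\mu$. Let $M_a$ be the centralizer of $a$, and let $U_+,U_-$ be the unipotent radicals of the two parabolic subgroups defined by $\pm a$, suitably ordered. The image in $G(E)\times G(E)$ of the stabilizer of $(L_0,L_a)$ contains $U_+(E)\times U_-(E)$ and the diagonal $M_a(E)$. By the first group we move both points into the fixed locus of $a$, which is a union of flag varieties of $M_a$. By the Bruhat decomposition of $M_a$ we then make both points fixed by the torus. Thus we may assume $N=L_m$ and $N'=L_{a+m'}$, with $m,m'$ conjugate to $\mu$. By hypothesis $a'=a+m'-m$ is conjugate to $a$.

Let $w_\alpha$ be the diameter of the set $\{0,\alpha(a),\alpha(a+m'),\alpha(m)\}$. The length in question is $\sum_{\alpha>0}(w_\alpha-|\alpha(a)|)$. Going once around the quadrilateral, we get
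\begin{equation}\label{perimeter}
2w_\alpha\le|\alpha(a)|+|\alpha(m')|+|\alpha(a')|+|\alpha(m)|.
\end{equation}
Summing over $\alpha>0$ gives the inequality.

Suppose $\alpha(a)>0>\alpha(a')$ for some root $\alpha$. Then $\alpha(a)=\alpha(m)=1$ and $\alpha(m')=-1$, so \eqref{perimeter} reads $2\le4$ and is strict. Hence, in the case of equality, $a$ and $a'$ lie in one closed chamber. Being conjugate, they are equal, and $m=m'$.
\end{proof}

For $g\in G(\QQ_p)$, let $Y\to X\times X$ be the Hecke correspondence of $K_pgK_p$. Let $\mathcal Y$ be the normalization of $(\calx\times\calx)_{\ZZ_p}$ in $Y_{\QQ_p}$. It is finite over $(\calx\times\calx)_{\ZZ_p}$ and flat over $\ZZ_p$. The push-forward of its special fiber is a cycle of dimension $27$ on $(\calx\times\calx)_{\FF_p}$. By linearity we obtain a cycle $\spe(A)$ for each spherical Hecke operator $A$ at $p$.

\begin{proposition}\label{dominant}
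Every irreducible component of $\mathcal Y_{\FF_p}$ dominates a component of $\calx_{\FF_p}$ under the first projection.
\end{proposition}

\begin{proof}
Let $R$ be the completed local ring of $\mathcal Y$ at the generic point of the component. Let $\kappa$ be its residue field, and let $x,y\in\calx(\kappa)$ be the two projections. The two pull-backs of the $p$-adic local system $\mathfrak g$ to $R[1/p]$ are isomorphic as Lie algebras over $\QQ_p$. Apply Theorem \ref{model} (3) and the functor $D_{\rm cris}$ for an imperfect residue field \cite{Br}. We get an isomorphism
\[\calg_x[1/p]\simeq\calg_y[1/p]\]
over a Cohen ring of $\kappa$, which respects $\varphi$, $\nabla$ and the bracket.

Over $W(\overline\kappa)$ we can therefore regard $L=\calg_x$ and $L'=\calg_y$ as vertices of one building. The Frobenius $\varphi$ acts on it, and preserves relative positions because $G$ is split over $\QQ_p$. By Theorem \ref{model} (3), $\varphi^{-1}L=\sum p^{-i}\Fil^iL$. So $(L,\varphi^{-1}L)$ has relative position $\mu$, and
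\begin{equation}\label{tangent}
L/(L\cap\varphi^{-1}L)=(\calg/\Fil^0)_x .
\end{equation}
The same holds for $L'$.

For $n\ge0$, let $y_n$ be the image of $y$ under the $n$-th power of Frobenius. Its lattice is identified with $\varphi^nL'$. Let $E$ be the separable closure of $\FF_p(x,y_n)$ in $\overline\kappa$, and let $O$ be a Cohen ring of $E$. Morphisms of $F$-isocrystals descend along finite purely inseparable extensions, since a power of Frobenius factors through such an extension. So the four vertices
\[L,\quad \varphi^nL',\quad\varphi^{-1}L,\quad\varphi^{n-1}L'\]
are defined over $O$, in one Lie algebra with connection, and the first two are stable under $\nabla$. They satisfy the hypothesis of Lemma \ref{building}. As in its proof, choose a Chevalley basis in which all four have the form $L_a$.

The space $\mathrm{Der}(E)$ has dimension $27$ over $E$, and it injects into $T_x\oplus T_{y_n}$. Lift $\partial\in\mathrm{Der}(E)$ to $O$, and write $\nabla_\partial=\partial+\mathrm{ad}\,B$ in our basis. Since the first two lattices are stable, $B\in L\cap\varphi^nL'$. By \eqref{tangent}, the two Kodaira--Spencer classes of $\partial$ are the classes of $B$ modulo $\varphi^{-1}L$ and modulo $\varphi^{n-1}L'$. Theorem \ref{model} (2) therefore gives an injection
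\begin{equation}\label{injection}
\mathrm{Der}(E)\hookrightarrow\frac{L\cap\varphi^nL'}{L\cap\varphi^nL'\cap\varphi^{-1}L\cap\varphi^{n-1}L'}.
\end{equation}
So equality holds in Lemma \ref{building}, and the four vertices are $L_0$, $L_{a_n}$, $L_{m_n}$, $L_{a_n+m_n}$.

Let $\delta_n$ be the Euclidean distance from $L$ to $\varphi^nL'$. Then
\[\delta_n=|a_n|,\qquad\delta_{n-1}=|a_n+m_n|,\qquad\delta_{n+1}=|a_n-m_n|.\]
The parallelogram law gives $\delta_{n+1}^2+\delta_{n-1}^2=2\delta_n^2+2|\mu|^2$ for all $n\geq0$. Hence $\delta_n^2=|\mu|^2n^2+2bn+\delta_0^2$ for a constant $b$. It follows that $(a_n,m_n)=-n|\mu|^2-b$, and so $|a_n+nm_n|=\delta_0$.

Take $n$ large. Then $\alpha(a_n)<0$ whenever $\alpha(m_n)=1$, and therefore $L_0\cap L_{a_n}\subset L_{a_n+m_n}$. Thus the last lattice may be omitted in \eqref{injection}. This means that $\mathrm{Der}(E)\to T_x$ is injective, so $\FF_p(x)$ has transcendence degree $27$.
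\end{proof}

\section{The congruence relation}

Let $P=MU$ be the Siegel parabolic subgroup of $G$, so that $U$ is the exceptional Jordan algebra $\mathfrak J$. Let $\nu$ be the central cocharacter of $M$ such that $\nu(t)$ acts on $U$ as multiplication by $t$. It is conjugate to $\mu$.

Embed $X$ in a projective space by modular forms $f_0,\dots,f_r$ of one weight, rational over $\QQ$. After enlarging $S$, this embedding extends to $\calx$. For $g\in G(\AAA_f)$ we have Fourier expansions
\[f_i(Z,g)=\sum_{T\ge0}a_i(T,g)q^T,\qquad q^T=\exp(2\pi\sqrt{-1}(T,Z)).\]
We use the $q$-expansion principle for the canonical model (\cite[Section 6]{Ha}, \cite[Chapter 12]{Pi}). It says that, after multiplying the $f_i$ by a common constant, we have $a_i(T,g)\in\QQ^{\rm ab}$ and
\begin{equation}\label{qexp}
\sigma(a_i(T,g))=a_i(T,\nu(\chi(\sigma))g)\qquad(\sigma\in\mathrm{Gal}(\overline\QQ/\QQ)),
\end{equation}
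where $\chi(\sigma)\in\widehat\ZZ^\times$.

Fix $\overline\QQ\subset\overline\QQ_p$. Consider the ring of series $\sum a_Tq^T$ such that, for some $n$, the index $T$ runs over $n^{-1}\mathfrak J(\ZZ)_{\ge0}$ and $a_T\in\ZZ_p[\zeta_n]$. Let $\calk$ be its field of fractions, with the Gauss valuation.

\begin{lemma}\label{cusp}
After enlarging $S$, the following hold for $p\notin S$.
\begin{itemize}
\item[(1)] For every $g\in G(\AAA_f)$, the expansions of the $f_i(Z,g)$ define a point $x_g\in X(\calk)$.
\item[(2)] Every generic point of $\calx_{\FF_p}$ is the reduction of some $x_g$ with $g_p=1$.
\item[(3)] Let $u\in U(\QQ_p)$, and regard $\nu(p)$ as an element of $G(\QQ_p)$. If one of $x_g$, $x_{ug}$, $x_{\nu(p)^{-1}g}$ has a reduction in $\calx$, then all three do, and
\[\bar x_{ug}=\bar x_g,\qquad\bar x_{\nu(p)^{-1}g}=\mathrm{Frob}(\bar x_g).\]
\end{itemize}
\end{lemma}

\begin{proof}
(1) The holomorphic Eisenstein series of level one generate a ring of transcendence degree $28$ \cite{Ba2}. Each has rational Fourier coefficients with bounded denominators (\cite{Ba1}, \cite{Kar}). Each $f_i(Z,g)$ is algebraic over this ring.

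Grade the series by the trace of $T$, so that they become power series in one variable whose coefficients are Laurent polynomials. By Eisenstein's theorem on algebraic power series, the coefficients of $f_i(Z,g)$ become integral after inverting one non-zero Laurent polynomial. That polynomial has Gauss norm $1$ for almost all $p$, so the $a_i(T,g)$ are $p$-integral for almost all $p$.

Let $P(\QQ)^+$ be the subgroup of $P(\QQ)$ preserving the exceptional domain. Its elements change $x_g$ by a substitution $q^T\mapsto\zeta q^{T'}$, with $\zeta$ a root of unity. Since $P(\QQ)^+\backslash G(\AAA_f)/K$ is finite, (1) follows.

(2) Choose one $g$ for each component of $X(\CC)$, with $g_p=1$ for almost all $p$. Some $27$ of the ratios $f_i/f_j$ have a non-zero Jacobian determinant with respect to the logarithmic derivatives in $q$. It is non-zero modulo almost all $p$. Hence the reduction of $x_g$ has transcendence degree $27$. For almost all $p$, it is then the generic point of the reduction of that component.

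(3) We have $a_i(T,ug)=\psi((T,u))a_i(T,g)$, where the values of the character $\psi$ are roots of unity of $p$-power order. So $x_{ug}$ is the image of $x_g$ under an automorphism of the valued field $\calk$ which is trivial on the residue field.

Next take $\sigma\in\mathrm{Gal}(\overline\QQ_p/\QQ_p)$ such that $\chi(\sigma)$ is $1$ at $p$ and $p$ at the other primes. The automorphism $\sum a_Tq^T\mapsto\sum\sigma(a_T)q^{pT}$ preserves the valuation and induces the $p$-th power on the residue field. By \eqref{qexp} and the invariance under $\nu(p)\in G(\QQ)$, it sends $x_g$ to $x_{\nu(p)^{-1}g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}]
Write $H_p(X)=\sum A_iX^i$. We first prove the identity of cycles
\begin{equation}\label{cycles}
\sum_i(1\times\mathrm{Frob}^i)_*\spe(A_i)=0.
\end{equation}
By Proposition \ref{dominant} it suffices to compute the fiber over each generic point $\bar x_{g_0}$ given by Lemma \ref{cusp} (2). The scheme $\mathcal Y$ is flat over the discrete valuation ring of $\calx$ at this point. So the fiber is
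\[\sum_i\sum_{h\in G(\QQ_p)/K_p}A_i(h)\,[\bar x_{\nu(p)^{-i}hg_0}],\]
where points without a reduction in $\calx$ are omitted. By Lemma \ref{cusp} (3), this depends only on the image of $\sum\nu(p)^{-i}A_i$ in
\[\QQ[U(\QQ_p)\backslash G(\QQ_p)/K_p]=\QQ[M(\QQ_p)/M(\ZZ_p)].\]
The image of $A_i$ is $\delta_P^{-1/2}$ times its Satake transform to $M$. After multiplication by $\delta_P^{1/2}$, the element $\nu(p)^{-1}$ has Satake transform $p^{27/2}e^{-\nu}$. This is a root of $H_p$, since $-\nu\in\Omega$. Hence the image vanishes, and \eqref{cycles} is proved.

We now add coefficients. On $Y$ the two pull-backs of $\mathcal P_\ell$ are isomorphic. The isomorphism extends to the normal scheme $\mathcal Y$. Frobenius gives such an isomorphism too. So each component occurring in \eqref{cycles} carries an isomorphism of the two torsors over a finite extension of its function field. The component is dominant, so its monodromy group is open in $K_\ell$ and has trivial centralizer. The isomorphism is therefore unique.

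Consequently \eqref{cycles} holds for the cycle classes with coefficients in $W^\vee\boxtimes W$. These classes define maps $H^*_c(W)\to H^*(W)$, compatibly with specialization. The $i$-th term defines $A_i\Fr_p^i$. This proves the theorem.
\end{proof}

\section{Comparison with a compact form}

Fix a prime $v$. Let $G'$ be the inner form of $G$ which is compact at infinity and split at every $p\ne v$. Fix $K'=\prod K'_p$ with $K'_v$ an Iwahori subgroup. Take $K_p=K'_p$ for $p\ne v$. Take $K_v$ so small that $K$ is neat, and that both the Euler--Poincar\'e function on $G(\QQ_v)$ and a fixed transfer of $1_{K'_v}$ are bi-invariant under it. Let $S\ni v$ be as in Theorem \ref{congruence}.

A function on a $p$-adic group is \emph{stabilizing} if its transfer to every proper endoscopic group is zero. We use the stable trace formula of Arthur \cite{A2},
\[I^G_{\rm disc}(f)=\sum_{G_1}\iota(G,G_1)S^{G_1}_{\rm disc}(f^{G_1}),\]
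where $G_1$ runs over the elliptic endoscopic data. For the weighted fundamental lemma on which it rests, see \cite{CL} and \cite{HD}.

\begin{lemma}\label{transfer}
Let $\xi$ be regular, and let $f$ and $f'$ be factorizable test functions on $G(\AAA)$ and $G'(\AAA)$. Suppose that
\begin{itemize}
\item[(a)] $f_\infty$ is a pseudo-coefficient of any one of the $D_{\pm\beta}$, and $f'_\infty$ is the character of $V_\xi$;
\item[(b)] $f_p=f'_p$ for $p\ne v$, and $f_v,f'_v$ have the same stable transfer;
\item[(c)] $f_w$ and $f'_w$ are stabilizing for some prime $w$.
\end{itemize}
Then, for each system of unramified Hecke eigenvalues, the traces of $f$ and $f'$ on the corresponding parts of the discrete spectra agree up to a non-zero constant.
\end{lemma}

\begin{proof}
The infinitesimal character is regular, so $I_{\rm disc}$ is the trace on the discrete spectrum. By (c), only the split inner form contributes to either stable trace formula. By (a) and (b), the transfers to it agree up to sign. Unramified Hecke operators separate the finitely many systems which occur.
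\end{proof}

\begin{proposition}\label{steinberg}
Let $\pi$ be as in Theorem \ref{main}, with $\pi^K\ne0$. Its Hecke eigenvalues occur on $G'$ in weight $\xi$ and level $K'$. For every $\beta$, they also occur in a cusp form on $G$ of level $K$ with archimedean component $D_{\pm\beta}$.
\end{proposition}

\begin{proof}
Take Euler--Poincar\'e functions at $v$, and $1_{K_p}$ at the other primes. By \cite[Theorems 2 and 2$'$]{Ko}, the former are stabilizing and match up to sign. The only unitary representations on which they have non-zero trace are the Steinberg and the trivial representation. By strong approximation, a cuspidal representation of $G(\AAA)$ is not trivial at $v$. So the trace on $G$ is non-zero when $f_\infty$ is a pseudo-coefficient of $\pi_\infty$. Now apply Lemma \ref{transfer} in both directions.
\end{proof}

Fix a prime $\ell$, and let $\mathcal H$ be the spherical Hecke algebra over $\ZZ_{(\ell)}$ outside $S\cup\{\ell\}$. Let $\TT$ be the inverse limit of the images of $\mathcal H$ on the spaces of $\ZZ/\ell^m$-valued functions on $G'(\QQ)\backslash G'(\AAA_f)/K'^\ell J$, where $J\subset G'(\QQ_\ell)$ is open compact. The ring $\TT$ is profinite and $\ZZ_\ell$-flat. Every eigenform on $G'$ of tame level $K'^\ell$, of any weight, defines a continuous character $\TT\to\Ql$.

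Fix a regular weight $\xi_0$. Call such a character \emph{complete} if, for every $\beta$, it occurs in a cusp form on $G$ of tame level $K^\ell$ whose archimedean component is the $D_{\pm\beta}$ of weight $\xi_0$.

\begin{proposition}\label{density}
\begin{itemize}
\item[(1)] An element of $\TT$ which is killed by all complete characters is zero.
\item[(2)] A non-zero element $D\in\mathcal H$ is not a zero divisor in $\TT$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $C\subset G'_{\QQ_\ell}$ be an unramified maximal torus of Coxeter type. A Coxeter element $w$ of $E_7$ has $\det(1-w)=2$, so its fixed points on $\widehat C$ form the center of $\widehat G$. Hence $C$ comes from no proper endoscopic group.

Choose a regular $X_0\in\mathrm{Lie}\,C$. Choose a lattice $L^*$ in $\mathrm{Lie}\,G'(\QQ_\ell)$ in which $X_0$ is primitive, and such that every element of $X_0+\ell L^*$ has centralizer conjugate to $C$. The sum of $\ZZ_\ell X_0$ and a sufficiently small lattice will do. Let $L$ be the dual lattice, and let $\psi$ be a character of $\QQ_\ell$ with kernel $\ZZ_\ell$. For $m$ large put
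\[J_m=\exp(\ell^{2m}L),\qquad\theta_m(\exp Y)=\psi(\ell^{-3m}\langle X_0,Y\rangle).\]
Then $\theta_m$ is a character of $J_m$ of order $\ell^m$.

Let $e$ be the idempotent of a non-trivial power of $\theta_m$. The Fourier transform of $e\circ\exp$ is supported in $\QQ_\ell^\times(X_0+\ell L^*)$, so it is cuspidal and stabilizing. Endoscopic transfer commutes with the Fourier transform \cite{Wa}. Hence $e$ is cuspidal and stabilizing.

Apply Lemma \ref{transfer} with $f'_\ell=e$ and $f'_p=1_{K'_p}$ for $p\ne\ell$. If $\ell=v$, a stabilizing $f_v$ matching $e$ exists by \cite[Proposition 3.5]{A1}. The trace of $f'$ is a positive multiple of a dimension. We conclude that every eigenform of weight $\xi_0$ which transforms under $J_m$ by a non-trivial power of $\theta_m$ is complete.

Now let $t\in\TT$ be killed by all complete characters. Let $B_m$ be the quotient of $\ZZ_\ell[J_m/\ker\theta_m]$ by the sum of all group elements, and let $V^\circ$ be a lattice in $V_{\xi_0}$. Then $t$ kills the forms of level $J_m$ with values in $V^\circ\otimes B_m$. The module $B_m$ has the trivial module $\ZZ/\ell^m$ as a quotient. For $m$ large, $J_m$ acts trivially on $V^\circ/\ell^m$ and freely on $G'(\QQ)\backslash G'(\AAA_f)/K'^\ell$. So $t$ kills all $\ZZ/\ell^m$-valued functions of level $J_m$. Letting $m\to\infty$, we get $t=0$.

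(2) Let $J$ be a small uniform pro-$\ell$ open subgroup of $G'(\QQ_\ell)$. Put $J(n)=J^{\ell^n}$ and $i_n=[J:J(n)]$, and let $\mathcal S_n$ be the space of $\Ql$-valued functions of level $K'^\ell J(n)$.

We claim that the kernel of $D$ on $\mathcal S_n$ has dimension $o(i_n)$. For fixed $A\in\mathcal H$ and large $n$, only the identity contributes to the trace formula for $A$ on $\mathcal S_n$. So $\tr(A\mid\mathcal S_n)=A(1)\dim\mathcal S_n$. Thus the spectral measure of $D^*D$ on $\mathcal S_n$ tends weakly to its distribution under the Plancherel measure. This limit has no atom at $0$, since $D$ is a non-zero polynomial in the Satake parameters. The claim follows.

The dual of the space of continuous $\ZZ_\ell$-valued functions of tame level $K'^\ell$ is free of some finite rank $h$ over the Noetherian domain $\ZZ_\ell[[J]]$. If $0\ne t\in\TT$, the cokernel of $t$ on it has rank at most $h-1$. By Harris's theorem \cite[Theorem 2.1]{BLLS}, the $J(n)$-coinvariants of a finitely generated module of rank $h'$ have $\ZZ_\ell$-rank $h'i_n+o(i_n)$. Hence $\dim t\mathcal S_n\ge i_n-o(i_n)$. By the claim, $Dt\ne0$.
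\end{proof}

\section{Galois representations}

Let $\widehat T\subset\GG_m^\Omega$ be the maximal torus of $\widehat G$. Put $\widetilde T=\GG_m\widehat T$ and $\widetilde G=\GG_m\widehat G\subset GSp_{56}$. Call $t\in\GG_m^\Omega$ \emph{separated} if no ratio $t_\beta/t_{\beta'}$ with $\beta\ne\beta'$ is a root of unity of order at most $56$. We use the same word for an element of $GL_{56}$ with such eigenvalues.

\begin{lemma}\label{rigid}
For $p\notin S\cup\{\ell\}$ there is a non-zero $D_p\in\mathcal H$, in the Hecke algebra at $p$, with the following property. If $c\in\widehat T$ and $D_p(c)\ne0$, then $c$ is separated, and every map $\phi:\Omega\to\Omega$ with $(c_{\phi(\beta)})_\beta\in\widehat T$ is bijective.
\end{lemma}

\begin{proof}
It suffices to show that a map $\phi$ with $(c_{\phi(\beta)})_\beta\in\widehat T$ for \emph{all} $c\in\widehat T$ is bijective. For then the elements to be avoided form a proper closed subset, which is defined over $\QQ$ and stable under the Weyl group and under $-1$.

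Such a $\phi$ is the restriction of a linear map. We have $(\beta,\beta)=\frac32$, and $(\beta,\beta')=\pm\frac12$ for $\beta'\ne\pm\beta$. So the $28$ tensors $\beta\otimes\beta$ have a non-singular Gram matrix, and form a basis of $\mathrm{Sym}^2\RR^7$. Since $|\phi(\beta)|=|\beta|$ for all $\beta$, the linear map is an isometry.
\end{proof}

We now choose $\xi_0$. Let $\lambda_0$ be its infinitesimal character, and put $h_\beta=\frac{27}2+\langle\lambda_0,\beta\rangle$. Avoiding finitely many hyperplanes, we may assume:
\begin{itemize}
\item[(i)] $h_{\beta_1}-h_{\beta_2}=h_{\beta_3}-h_{\beta_4}$ only if $\beta_1-\beta_2=\beta_3-\beta_4$;
\item[(ii)] if $w$ is a permutation of $\Omega$ and $(h_\beta)_\beta\in\mathrm{Lie}(w\widetilde T)$, then $w\widetilde T=\widetilde T$.
\end{itemize}
Let $\Gamma$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{\ell,\infty\}$. By Hermite's theorem it has finitely many quotients of order at most $56!$. Choose a non-empty finite set $\Sigma$ of primes outside $S\cup\{\ell\}$ such that, in each non-trivial one of these quotients, some $\Fr_p$ with $p\in\Sigma$ is non-trivial. Call a complete character $x$ \emph{good} if $x(D_p)\ne0$ for all $p\in\Sigma$.

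\begin{lemma}\label{good}
Let $x$ be good. There is a continuous homomorphism $r_x:\Gamma\to\widetilde G(\Ql)$ with similitude character $\chi^{-27}$ such that
\begin{itemize}
\item[(1)] $r_x(g)$ is separated for $g$ in a dense open subset of $\Gamma$;
\item[(2)] $\det(X-r_x(\Fr_p))=x(H_p(X))$ if $r_x(\Fr_p)$ is separated or if $x(D_p)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho$ be the semisimplification of the $x$-eigenspace in $H^{27}_!(V_{\xi_0})$, at a sufficiently deep level at $\ell$. By Theorem \ref{congruence}, the eigenvalues of $\rho(\Fr_p)$ are roots of $x(H_p)$. Let $R$ be the Zariski closure of $\rho(\Gamma)$. Let $T\subset B$ be a maximal torus and a Borel subgroup of $R^\circ$, and let $Z$ be the centralizer of $T$ in $R$.

By Chebotarev's theorem, every element of $R$ has at most $56$ distinct eigenvalues. We may assume that the Hodge--Tate cocharacter lies in $T$. By Theorem \ref{hodge} it has the $56$ distinct weights $h_\beta$. So $T$ has exactly $56$ weights, which we label by $\Omega$ accordingly. Let $z\in Z$. Considering $zt$ for a general $t\in T$, we see that $z$ is a scalar on each weight space. Thus $Z\subset\GG_m^\Omega$.

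We first show that $R=R^\circ Z$. The group $R/R^\circ Z\simeq N_R(T,B)/Z$ acts faithfully on $\Omega$. If it is not trivial, some $\Fr_p$ with $p\in\Sigma$ has non-trivial image in it. The semisimple part of $\rho(\Fr_p)$ is $R^\circ$-conjugate to an element of $N_R(T,B)$. This element permutes the weight spaces with a cycle of some length $n$, $2\le n\le56$. So it has two eigenvalues whose ratio is a primitive $n$-th root of unity. This contradicts $x(D_p)\ne0$.

Next we show that $Z\subset\widetilde T$. Let $z\in Z$. The elements of $zT$ which are conjugate to the semisimple part of some $\rho(\Fr_p)$ are Zariski dense in $zT$. If such an element is separated, its coordinates are all the roots of $x(H_p)$, so it lies in $w\widetilde T$ for a permutation $w$. Since $zT$ is irreducible, $zT\subset w\widetilde T$ for one $w$. Then $T\subset w\widetilde T$, and $w\widetilde T=\widetilde T$ by (ii).

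By (i), $\widetilde T$ normalizes each root subgroup of $R^\circ$. So $R_1=\widetilde TR^\circ$ is a connected reductive group with maximal torus $\widetilde T$, and it contains $R$. Its Weyl group acts on $\Omega$ by isometries, so it is contained in the Weyl group of $E_7$. Hence each root of $R_1$ is proportional to a root of $E_7$. It is also a difference of two elements of $\Omega$, so it has square length $2$, $4$ or $6$. Therefore it is a root of $E_7$. It follows that $R_1$ is isomorphic to a subgroup of $\widetilde G$ by a map which is the identity on $\widetilde T$. Let $r_x$ be the composite of $\rho$ with this map.

Each component of $R$ contains separated elements, which gives (1). The matrices $r_x(g)$ and $\rho(g)$ have the same set of eigenvalues. This gives (2) when $r_x(\Fr_p)$ is separated. For such $p$, let $s$ be the similitude factor. The set of eigenvalues is stable under $y\mapsto p^{27}/y$ and under $y\mapsto s/y$, hence under multiplication by $s/p^{27}$. So $s=p^{27}$, and the similitude character is $\chi^{-27}$ by density.

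Finally, for any $p$, the eigenvalues of $p^{-27/2}r_x(\Fr_p)$ form an element $(c_{\phi(\beta)})_\beta$ of $\widehat T$, where $c$ is the Satake parameter of $x$ at $p$. If $x(D_p)\ne0$, then $\phi$ is bijective by Lemma \ref{rigid}.
\end{proof}

\begin{theorem}\label{galois}
Let $y:\TT\to\Ql$ be the character of an eigenform on $G'$. There is a continuous semisimple $r:\Gamma\to GL_{56}(\Ql)$ such that
\[\det(X-r(\Fr_p))=y(H_p(X))\quad\text{for all }p\notin S\cup\{\ell\}.\]
If the irreducible constituents of $r$ are pairwise non-isomorphic, then $r$ is symplectic with similitude character $\chi^{-27}$.
\end{theorem}

\begin{proof}
If $t\in\TT$ is killed by all good characters, then $t\prod_{p\in\Sigma}D_p$ is killed by all complete ones. So $t=0$ by Proposition \ref{density}. Hence $\TT$ is a compact subring of $\prod_x\Ql$, where $x$ runs over the good characters.

Put $\tau(g)=(\tr r_x(g))_x$. Given $g\in\Gamma$ and finitely many $x$, there are Frobenius elements arbitrarily close to $g$ at which these $r_x$ are all separated. By Lemma \ref{good} (2), $\tau(g)$ is therefore a limit of Hecke operators, and $\tau(g)\in\TT$. Thus $\tau:\Gamma\to\TT$ is a continuous pseudo-character of dimension $56$.

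Let $P_g(X)\in\TT[1/\ell][X]$ be its characteristic polynomial at $g$. By Lemma \ref{good} (2), $D_p\cdot(P_{\Fr_p}-H_p)$ is killed by all good characters, so it is zero. By Proposition \ref{density} (2), $P_{\Fr_p}=H_p$. By \cite[Theorem 1]{Ta}, $y\circ\tau$ is the trace of a representation $r$ as required.

By Chebotarev's theorem, $r\simeq r^\vee\otimes\chi^{-27}$. Let $*$ be the anti-involution of the group algebra given by $g\mapsto\chi^{-27}(g)g^{-1}$. Since $r_x$ is symplectic, the characteristic polynomial of $r_x(a+a^*)$ is a square for every $a\in\ZZ[\Gamma]$. This is a Zariski closed condition on the coefficients. So it holds for $r$, and then for all $a\in\Ql[\Gamma]$.

Suppose that $r$ is multiplicity free and has a constituent which is orthogonal with multiplier $\chi^{-27}$. Choose $a$ acting on it as an orthogonal projection of rank one, and as zero on the other constituents. Then $r(a+a^*)$ has characteristic polynomial $X^{55}(X-2)$, which is not a square. So every self-dual constituent is symplectic. The other constituents occur in dual pairs.
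\end{proof}

\section{Functional equation of the standard $L$-function}

Let $\pi$ be as in Theorem \ref{main}, and choose the level in Section 5 so that $\pi^K\ne0$. The Hecke eigenvalues of $\pi$ lie in a number field, since they occur on $G'$. For every $\ell$ and every isomorphism $\Ql\simeq\CC$, Proposition \ref{steinberg} and Theorem \ref{galois} give a representation $r$ with
\begin{equation}\label{match}
\det(X-r(\Fr_p))=\det(X-p^{27/2}c_p)\qquad(p\notin S\cup\{\ell\}).
\end{equation}

\begin{proposition}\label{system}
The representation $r$ is pure of weight $27$ and symplectic with similitude character $\chi^{-27}$. It is de Rham at $\ell$, with the distinct Hodge--Tate weights $\frac{27}2+\langle\lambda,\beta\rangle$, and it is crystalline at $\ell$ for almost all $\ell$.
\end{proposition}

\begin{proof}
Let $\rho$ be the semisimplified eigenspace of $\pi$ in $H^{27}_!(X_{\overline\QQ},V_\xi)$. Let $R$ be the Zariski closure of the image of $r\oplus\rho$, and let $T\subset R$ be a maximal torus. By Theorem \ref{congruence} and \eqref{match}, every eigenvalue of $\rho(g)$ is an eigenvalue of $r(g)$, for all $g\in R$. By Proposition \ref{steinberg} and Theorem \ref{hodge}, $T$ has at least $56$ weights on $\rho$. So $r$ and $\rho$ have the same weights, and each occurs once in $r$. In particular $r$ is multiplicity free, hence symplectic.

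The kernel of $\rho$ in $R$ contains no non-trivial torus. So it is finite, and it centralizes $T$. Let $z$ belong to it. Comparing the eigenvalues of $\rho(zt)=\rho(t)$ with those of $r(zt)$ for a general $t\in T$, we get $r(z)=1$. Hence $\rho$ is faithful on $R$, and $r$ lies in the tensor category generated by $\rho$. So $r$ is de Rham or crystalline whenever $\rho$ is. The Hodge--Tate weights and the purity follow from those of $\rho$, because the weights of $T$ are the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (1) follows from purity and \eqref{match}.

After enlarging $S$, the representations $r$ form a weakly compatible system. It is pure, has distinct Hodge--Tate weights, and is symplectic with odd similitude character. Patrikis and Taylor \cite[Theorem 2.1 and Corollary 2.2]{PT} prove the following for such a system: it becomes automorphic over a totally real Galois extension; it is strictly pure; and its completed $L$-function is meromorphic and satisfies the expected functional equation. This gives (2), the factors $L_p(s)$, and the functional equation in (3). By strict purity, the $L_p(s)$ are holomorphic for $\mathrm{Re}\,s>0$. It remains to show that $L^S(s,\pi)$ is holomorphic for $\mathrm{Re}\,s\ge\frac12$.

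The group $G$ is the adjoint quotient of the Levi subgroup of the Heisenberg parabolic in the $\QQ$-form of $E_8$ attached to $\mathfrak J$. Form the Eisenstein series induced from $\pi$. By \cite{La}, its intertwining operator is the product of
\begin{equation}\label{constant}
\frac{L^S(s,\pi)\,\zeta^S(2s)}{L^S(s+1,\pi)\,\zeta^S(2s+1)}
\end{equation}
and the local intertwining operators at $S\cup\{\infty\}$, none of which is the zero operator at any $s$. Its poles in $\mathrm{Re}\,s>0$ are real and simple, and the residues of the Eisenstein series there are square integrable \cite[IV.3.11]{MW}.

For $\mathrm{Re}\,s\ge\frac12$, the denominator of \eqref{constant} is holomorphic and non-zero by (1). Also $\zeta^S(2s)$ has no zero there, and has a pole at $s=\frac12$. So a pole $s_0$ of $L^S(s,\pi)$ in this half-plane is real and greater than $\frac12$. It forces the spherical constituent of the local induced representation $I_p(s_0)$ to be unitary for every $p\notin S$.

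By the proof of Proposition \ref{system} and Chebotarev's theorem, there is $p\notin S$ at which $c_p$ has distinct eigenvalues. They have absolute value $1$, and none equals $1$, since they come in inverse pairs. The representation $I_p(s)$ is an unramified principal series of split $E_8$. Its normalized intertwining operator is a product of rank one operators, with parameters $\beta(c_p)p^{-s}$ $(\beta\in\Omega)$ and $p^{-2s}$. For real $s\ge0$ these are all invertible, except the last one at $s=\frac12$. There its kernel is non-zero and proper, and its inverse has a simple pole.

Hence $I_p(s)$ is irreducible for real $s\geq 0$, $s\ne\frac12$. Its invariant Hermitian form is definite at $s=0$, and so on $[0,\frac12)$. At $s=\frac12$ the form changes sign exactly on the kernel. Therefore it is indefinite for every $s>\frac12$. So $s_0$ does not exist, and Theorem \ref{main} is proved.
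\end{proof}

\end{document}
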